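\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{natbib}
\usepackage{algorithm,algpseudocode}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\gap}{\mathrm{gap}}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{\bf\Large Oracle-efficient Contextual Bandits with\\
Square-root Regret under Adversarial Contexts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Contextual bandit algorithms for large policy classes access the class through
an offline optimization oracle. When both contexts and losses are adversarial,
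this requires some structure, such as a separator: a list of $d$ contexts on
which any two policies differ. For $K$ actions, $N$ policies and $T$ rounds,
Syrgkanis, Krishnamurthy and Schapire (2016) obtained regret
$O(d^{3/4}K\sqrt{\log N}\,T^{2/3})$ in this setting and left its improvement
open. This paper introduces a thinned perturbed leader algorithm with regret
$\widetilde O(d^{1/4}(\log N)^{3/4}\sqrt{KT})$, which has the optimal exponent
of $T$. The guarantee holds with high probability, at all times simultaneously,
against adaptive adversaries. Up to an additive term, $T$ can be replaced by the
loss of the best policy. The algorithm makes $\widetilde O(K)$ oracle calls per
round in expectation and also handles combinatorial semi-bandits. If any two
policies differ on a constant fraction of the separator, it attains the minimax
rate $\widetilde O(\sqrt{KT\log N})$. If no separator is supplied, it attains
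square-root regret for every class of bounded eluder dimension. The proof rests
on a dimension-free isolation inequality for logistic perturbations.
\end{abstract}

\newpage
\tableofcontents

\section{Introduction}

In a contextual bandit problem, a learner repeatedly observes a context, chooses
one of $K$ actions, and sees the loss of that action alone. Performance is
measured by regret, the excess of the learner's total loss over that of the best
of $N$ policies. The Exp4 algorithm \citep{auer2002} has regret
$O(\sqrt{KT\log N})$ over $T$ rounds with no assumption on how the data arise.
However, it maintains one weight per policy, which is infeasible for most
classes of interest. An \emph{oracle-efficient} algorithm instead calls a
routine that finds the best policy for a given data set, and otherwise runs in
polynomial time.

When both contexts and losses are adversarial, such an oracle is not sufficient
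by itself \citep{hazan2016}. \citet{sks2016} showed that it becomes sufficient
if the learner holds a \emph{separator}, a list of $d$ contexts on which any two
policies differ. Their regret bound is
\begin{equation}\label{eq:sks}
O\big(d^{3/4}K\sqrt{\log N}\;T^{2/3}\big),
\end{equation}
and they asked whether it can be improved without losing efficiency. To our
knowledge, \eqref{eq:sks} is still the best bound for this setting. It has four
limitations: (1) The exponent of $T$ is $2/3$, while the optimal exponent is
$1/2$. (2) The bound does not improve when some policy has a small loss.
Obtaining such a \emph{first-order} bound from an oracle is a separate open
problem of \citet{agarwal2017}. (3) It controls only the expected regret against
a fixed policy at a known horizon. (4) The separator must be computed before
learning begins.

We address all four with one algorithm, the Thinned Perturbed Leader (TPL). It
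has two components. The first is a leader perturbed by logistic noise on the
separator. We prove that a policy which leads with probability $p$ leads by a
margin $c$ with probability at least $p^{\exp(c)}$, whatever the dimension of
the noise. This controls the effect of large inverse propensity weights. The
second is a rejection step that removes a small amount of probability from every
action. Removing it raises the inverse propensity weights, and the increase
cancels the variance term of the analysis.

Let $L_T^*$ be the loss of the best policy. With probability at least
$1-\delta$, the regret of TPL is
\begin{equation}\label{eq:headline}
\widetilde O\Big(d^{1/4}(\log N)^{3/4}\sqrt{KL_T^*}
      +K\sqrt d\,(\log N)^{3/2}\Big)
\end{equation}
at every $T$, where $\widetilde O$ hides logarithms of $K$, $2+L_T^*$ and
$1/\delta$. The same algorithm attains the rate of Exp4, up to logarithms, for
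well-separated classes. It can also start from an empty list and collect
separating contexts as they arrive.

Section \ref{sec:related} discusses earlier work. Section \ref{sec:methods}
describes the setting, the algorithm and the main theorem. Section
\ref{sec:applications} evaluates the bound for several policy classes, and
Section \ref{sec:discussion} lists what remains open. Appendix
\ref{sec:technical} contains the proofs.

\subsection{Related Work}\label{sec:related}

\paragraph{Oracle-efficient Contextual Bandits}
For i.i.d.\ contexts and losses, \citet{agarwal2014} attain the optimal rate
with an offline oracle. For i.i.d.\ contexts and adversarial losses,
\citet{rakhlin2016} obtained $T^{3/4}$ and \citet{slks2016} obtained $T^{2/3}$.
\citet{banihashem2026} recently reached $\sqrt T$, up to logarithms, given
samples from the context distribution. All of these results use the randomness
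of the contexts. Reductions to online regression \citep{foster2020,foster2021}
allow adversarial contexts, but need a model for the conditional mean loss and
an online oracle. We assume neither random contexts nor a model for the losses.
The closest work is \citet{sks2016}, from which we take the setting and the
device of placing centered noise on the separator.

\paragraph{Stability of Perturbed Leaders}
Follow the perturbed leader \citep[FTPL,][]{kalai2005} is analyzed by showing
that a small change in the losses rarely changes the leader. This is closely
related to isolation lemmas \citep{mvv1987,beier2006}. Under full information,
\citet{dudik2020} generalized separator perturbations, and \citet{wang2022}
proved a multiplicative stability bound that yields first-order regret. For a
separator, their stability factor grows with $d$. \citet{block2025} obtained
first-order bounds for classes that are well separated under a known
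distribution. Our second setting is a bandit counterpart of theirs. For
semi-bandits without contexts, \citet{neu2016} used a one-sided multiplicative
bound, proved by shifting the noise. Part (b) of our Lemma \ref{lem:isolation}
is also a shift argument, whereas part (a) uses an induction to remove the
dimension. Geometric resampling and the logarithmic transformation of the loss
estimates are taken from \citet{neu2016}. We use the potential function view of
FTPL as in \citet{abernethy2014}.

\paragraph{First-order Regret under Bandit Feedback}
Discarding actions of small probability is a standard route to first-order
bounds \citep{allenberg2006,neu2015,lykouris2018}. With contexts, a plain
threshold gives only $(L_T^*)^{2/3}$. \citet{allenzhu2018} obtained
$\sqrt{L_T^*}$ in expectation by adding auxiliary experts that move probability
away from unlikely actions. Their algorithm enumerates the policies. Our
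rejection step moves probability in the same direction, with no auxiliary
experts and no fixed point to solve. Oracle-efficient first-order bounds are
known under a correct loss model \citep{foster2021} and, in a recent preprint
\citep{firstorder2026}, for arbitrary loss distributions. We know of none in
which both contexts and losses are adversarial.

\section{Methods}\label{sec:methods}

\subsection{Framework}

We work with the contextual semi-bandit model of \citet{sks2016}. There are
$K\ge2$ components, and an action is a subset of $[K]$ with at most $m$
elements. Ordinary contextual bandits are the case in which $m=1$ and every
action is a singleton. For $c\in\mathbb R^K$ and $A\subseteq[K]$, write
$c(A):=\sum_{j\in A}c(j)$. A policy maps contexts to actions. The policy class
$\Pi$ is finite, and the learner knows a number $N\ge\max\{|\Pi|,2\}$. We assume
the following.

\begin{enumerate}
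\item[(A1)] \textbf{Adaptive adversary:} The context $x_t$ and the loss vector
$\ell_t\in[0,1]^K$ may depend on the entire past, including the learner's past
random numbers. They are fixed before the random numbers of round $t$ are drawn.
\item[(A2)] \textbf{Semi-bandit feedback:} The learner sees $x_t$, plays an
action $A_t$, incurs $\ell_t(A_t)$, and observes $\ell_t(j)$ for $j\in A_t$.
\item[(A3)] \textbf{Oracle:} Given finitely many contexts $z_i$ and vectors
$c_i\in\mathbb R^K$, the oracle returns some $\pi\in\Pi$ minimizing
$\sum_i c_i(\pi(z_i))$.
\end{enumerate}
The best loss in hindsight and the realized regret are
\[
L_T^*:=\min_{\pi\in\Pi}\sum_{t=1}^T\ell_t(\pi(x_t)),
\qquad R_T:=\sum_{t=1}^T\ell_t(A_t)-L_T^* .
\]

\begin{definition}
Let $1\le h\le d$. A list of contexts $(z_1,\ldots,z_d)$, with repetitions
allowed, is an \emph{$h$-separator} if any two distinct policies differ at $z_i$
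for at least $h$ indices $i$. A \emph{separator} is a $1$-separator. The
\emph{eluder dimension} $d_E$ of $\Pi$ is the greatest length of a list in
which, for each $i$, some two policies agree at $z_1,\ldots,z_{i-1}$ and differ
at $z_i$.
\end{definition}
The last notion is that of \citet{russo2013}, specialized to discrete-valued
functions.

\subsection{Action Selection Using a Thinned Perturbed Leader}
\label{sec:selection}

\paragraph{An Overview of FTPL}
The learner holds a list $S=(z_1,\ldots,z_{|S|})$ and a learning rate $\eta>0$.
Time is divided into epochs. Let $\hat L_{t-1}(\pi)$ be the sum of the estimated
losses $\hat\ell_{t'}(\pi(x_{t'}))$ over the rounds $t'<t$ of the current epoch.
A \emph{draw} in round $t$ generates fresh independent variables $\xi_i(j)$ with
the logistic distribution function $F(z):=1/(1+e^{-z})$, and computes
\begin{equation}\label{eq:leader}
\hat\pi\in\argmin_{\pi\in\Pi}
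\Big\{\eta\hat L_{t-1}(\pi)+\sum_{i=1}^{|S|}\xi_i(\pi(z_i))\Big\}
\end{equation}
with one oracle call.

The draw is \emph{ambiguous} if some policy agrees with $\hat\pi$ on $S$ but not
at $x_t$. This never happens when $S$ is a separator. In general, it happens
exactly when
\[
\min_{\pi\in\Pi}\Big\{(K+1)\sum_{i}|\pi(z_i)\,\triangle\,\hat\pi(z_i)|
   -|\pi(x_t)\,\triangle\,\hat\pi(x_t)|\Big\}<0 .
\]
A second oracle call decides this, because
$|A\,\triangle\,B|=|B|+\sum_{j\in A}(1-2\I\{j\in B\})$. We say that a draw
\emph{contains} $j$ if it is unambiguous and $j\in\hat\pi(x_t)$. The probability
of this event is the propensity $p_t(j)$. The algorithm never computes it.

\paragraph{Outline of TPL}
Fix a thinning level $0<\theta\le1/(2K)$ and a confidence level
$\delta\in(0,1)$, and set $r_t:=\lceil6\log(4t^2/\delta)\rceil$. To \emph{test}
a component $j$, generate $U$ uniformly on $(0,r_t/\theta)$ and make at most
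$\lfloor U\rfloor$ fresh draws. The test stops and passes as soon as $r_t$ of
these draws contain $j$. Otherwise it fails.

To choose an action, make a candidate draw and independently test each component
that it contains. Accept the candidate if all its tests pass, and otherwise
start again. An ambiguous candidate contains no component, so it is always
accepted. The learner plays $A_t:=\hat\pi(x_t)$ for the accepted $\hat\pi$. Let
$B_t$ be the set of components contained in the accepted draw. Thus
$B_t=\emptyset$ if that draw is ambiguous, and $B_t=A_t$ otherwise.

For ordinary contextual bandits with a separator, this procedure plays $j$ with
probability roughly proportional to $(p_t(j)-\theta)_+$.

\subsection{Loss Estimation Using Resampled Inverse Propensities}

\paragraph{Construction of the Estimates}
Let $\gamma:=\theta/26$. For $j\notin B_t$, set $y_t(j)=\hat\ell_t(j)=0$. For
each $j\in B_t$, perform three steps.
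\begin{enumerate}
\item[(Step 1)] \textbf{Resampling:} Let $\tau$ be the number of fresh draws up
to and including the first one that contains $j$. Generate an independent copy
$\tau'$ in the same way.
\item[(Step 2)] \textbf{Weighting:} Set
$y_t(j):=\tau(1+\theta\tau')\,\ell_t(j)$.
\item[(Step 3)] \textbf{Transformation:} Set
$\hat\ell_t(j):=\gamma^{-1}\log\{1+\gamma y_t(j)\}$.
\end{enumerate}

\paragraph{Choice of Parameters}
The algorithm is tuned by one of two decreasing functions on $(0,1]$,
\[
\beta_1(p):=\log(e/p),\qquad
\beta_2(p):=h^{-1}\sqrt{2d\log(e/p)} .
\]
Write $\beta$ for the one in use. Epochs are indexed by pairs $(g,k)$ of
nonnegative integers. The stage $g$ counts the contexts appended to $S$, and $k$
counts the halvings of $\theta$ within that stage. Epoch $(g,k)$ uses
\begin{equation}\label{eq:parameters}
\begin{gathered}
\theta:=\frac{2^{-k}}{2K},\qquad
b:=\beta\Big(\frac{\theta}{2N}\Big),\qquad
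\eta:=\frac{\gamma}{mb},\qquad
\delta_{g,k}:=\frac{2^{-k}\delta}{16(g+1)^2},\\
W:=3\sqrt{m|S|\log N}+2\log N,\qquad
\Gamma_{g,k}:=m\big\{bW+\log(N/\delta_{g,k}^2)\big\}.
\end{gathered}
\end{equation}
Algorithm \ref{alg:tpl} gives the complete procedure. It needs no knowledge of
$T$, $L_T^*$ or $d_E$.

\begin{algorithm}[htbp]
\caption{Thinned Perturbed Leader (TPL)}\label{alg:tpl}
\begin{algorithmic}[1]
\Require Oracle for $\Pi$; $K$, $m$, $N$; initial list $S$; function $\beta$;
confidence level $\delta$.
\State Start epoch $(0,0)$. Every epoch starts with $\hat L\equiv0$ and the
parameters \eqref{eq:parameters}.
\For{$t=1,2,\ldots$}
\State Observe $x_t$. Draw and test candidates until one is accepted.
\State Play its action $A_t$ and compute $\hat\ell_t$ by Steps 1--3.
\If{the accepted draw is ambiguous}
\State Append $x_t$ to $S$ and start epoch $(g+1,0)$.
\ElsIf{the learner's loss in this epoch is at least $4^{k+1}K\Gamma_{g,k}$}
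\State Start epoch $(g,k+1)$.
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Regret of TPL}\label{sec:theory}

The first two cases of the theorem use the following assumptions on the initial
list.

\begin{assumption}\label{as:separator}
The initial list is a separator of length $d$.
\end{assumption}

\begin{assumption}\label{as:robust}
Every action is a singleton, $m=1$, and the initial list is an $h$-separator of
length $d\ge\log N$.
\end{assumption}

The condition $d\ge\log N$ can always be met by repeating the list, which leaves
$d/h$ unchanged. Define
\[
\Lambda_T:=\log\{NK(1+L_T^*)\},\qquad
\Psi_T(n):=m\Big\{\big(\sqrt{mn\log N}+\log N\big)\Lambda_T+\log(1/\delta)\Big\}.
\]

\begin{theorem}\label{thm:main}
Suppose (A1)--(A3) hold. There is a universal constant $C$ such that, with
probability at least $1-\delta$, Algorithm \ref{alg:tpl} satisfies
\begin{equation}\label{eq:main}
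R_T\le C\Big(\sqrt{K\,\bar\Gamma_T\,L_T^*}+K\,\bar\Gamma_T\Big)
\qquad\text{for all }T\ge1
\end{equation}
in each of the following cases:
\begin{itemize}
\item Assumption \ref{as:separator} holds, $\beta=\beta_1$, and
$\bar\Gamma_T:=\Psi_T(d)$.
\item Assumption \ref{as:robust} holds, $\beta=\beta_2$, and
$\bar\Gamma_T:=(d/h)\Lambda_T+\log(1/\delta)$.
\item The initial list is empty, $\beta=\beta_1$, and
$\bar\Gamma_T:=(d_E+1)\Psi_T(d_E)$.
\end{itemize}
In every case, the conditional expectation of the number of oracle calls in
round $t$, given the past, is $O(K\log(2t/\delta))$.
\end{theorem}

For ordinary contextual bandits, a policy is determined by its actions on the
separator, so we may take $\log N\le d\log K$. The first case then gives
\eqref{eq:headline}. Since $R_T$ and $L_T^*$ are at most $T$, it also gives
\[
R_T=\widetilde O\big(d^{1/4}(\log N)^{3/4}\sqrt{KT}\big)
   \le\widetilde O\big(\sqrt{dKT\log N}\big).
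\]
This improves the exponents of $T$, $K$ and $d$ in \eqref{eq:sks}. The right
side of \eqref{eq:main} depends on time only through $L_T^*$. In particular, if
some policy never incurs a loss, the learner's total loss stays bounded with
probability at least $1-\delta$. Each oracle query involves at most $t+|S|$
contexts, and the remaining work takes expected polynomial time.

The role of thinning can be seen from a short calculation. Suppose the learner
plays an action with propensity $p$ and loss $\ell$. The usual estimate $\ell/p$
raises the FTPL potential, measured in units of loss, by $\ell$ minus a
second-order term of order $\eta b\,\ell/p$. Summed over time, the second-order
terms need not be comparable to the learner's loss, which is the obstacle to
first-order bounds. After thinning, the appropriate weight is $(1+\theta/p)/p$,
so the first-order term becomes $\ell+\theta\ell/p$. For $\theta$ of order
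$\eta b$, the extra $\theta\ell/p$ cancels the second-order term. The price is
that the estimates are biased upward by a factor of at most $1/(1-K\theta)$.

\section{Application to Specific Policy Classes}\label{sec:applications}

Table \ref{tab:examples} compares the worst-case form of Theorem \ref{thm:main}
with \eqref{eq:sks} for four classes. The first two are the examples of
\citet{sks2016}.

\begin{table}[htbp]
\centering
\begin{tabular}{lcc}
\hline
Policy class & Bound \eqref{eq:sks} & Theorem \ref{thm:main}\\
\hline
Disjunctions of $n$ variables & $n^{5/4}T^{2/3}$ & $n\sqrt T$\\
Linear classifiers in $\mathbb R^n$, resolution $\epsilon$
 & $n^{5/4}\epsilon^{-3/4}T^{2/3}$ & $n\epsilon^{-1/4}\sqrt T$\\
Rankings of $K$ actions & $K^3T^{2/3}$ & $K^{7/4}\sqrt T$\\
Linear forms on $\mathbb F_K^n$, $K$ prime & $Kn^{5/4}T^{2/3}$ & $\sqrt{nKT}$\\
\hline
\end{tabular}
\caption{Regret under adversarial contexts and losses, omitting constants and
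logarithmic factors.}
\label{tab:examples}
\end{table}

\paragraph{Classes with an Explicit Separator}
The $n$ unit vectors separate monotone disjunctions. Linear classifiers whose
axis intercepts lie on a grid of $O(1/\epsilon)$ values have $d=O(n/\epsilon)$
and $\log N=O(n\log(1/\epsilon))$ \citep[Example 4]{sks2016}. In a sleeping
bandit problem, the context is the set of available actions, and a ranking plays
its highest available action. The $\binom K2$ pairs of actions separate the $K!$
rankings.

\paragraph{Well-separated Classes}
Suppose the learner can sample from a distribution under which any two policies
differ with probability at least $\rho$. This distribution need not be related
to the contexts that arrive. Sample $d=\lceil8\rho^{-1}\log(N^2/\delta)\rceil$
contexts. By the Chernoff bound, a given pair differs on fewer than $\rho d/2$
of them with probability at most $e^{-\rho d/8}$. Hence Assumption
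\ref{as:robust} holds with $d/h=2/\rho$, except with probability $\delta$. The
regret is then
\[
\widetilde O\big(\sqrt{KL_T^*\log N/\rho}+K\log N/\rho\big).
\]
For constant $\rho$, this matches the bound of \citet{allenzhu2018} up to
logarithms, without enumerating the policies.

For the linear forms $x\mapsto\ip ax$ on $\mathbb F_K^n$, the uniform
distribution gives $\rho=1/2$, and $\log N=n\log K$. Presenting each unit vector
for $T/n$ rounds produces $n$ independent $K$-armed problems. The lower bound of
\citet{auer2002} then gives regret $\Omega(\sqrt{nKT})$ for $T\ge nK$. The last
row of Table \ref{tab:examples} is therefore optimal up to logarithms, even
among inefficient algorithms.

\paragraph{Classes without a Known Separator}
Let $\phi$ be any map from contexts to $\mathbb F_K^n$, and let $\Pi$ be any set
of policies $x\mapsto\ip a{\phi(x)}$. The learner may be unable to construct
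separating contexts in advance. However, two policies can agree at
$z_1,\ldots,z_{i-1}$ and differ at $z_i$ only if $\phi(z_i)$ lies outside the
span of the earlier features. Thus $d_E\le n$, and the third case of Theorem
\ref{thm:main} gives regret $\widetilde O(n^{3/2}\sqrt{KT})$ from the oracle
alone.

\section{Discussion}\label{sec:discussion}

We have shown that an offline oracle and a small separator suffice for
square-root regret when both contexts and losses are adversarial. This settles
the exponent of the horizon in the separator setting of \citet{sks2016}. When
$d$ is polynomial in $K$ and $\log N$, it also provides, for adversarial data,
an oracle-efficient first-order bound of the kind requested by
\citet{agarwal2017}.

Several questions remain. First, we attain the information-theoretic dependence
on the policy class only for well-separated classes, and we prove no lower bound
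in terms of $d$ or $d_E$. Second, we do not improve the transductive setting of
\citet{sks2016}, where the list of contexts can be as long as $T$. Third, the
result is a reduction to an exact oracle with signed costs, as in their work.
The offline problem is NP-hard for many classes, and we do not treat approximate
oracles. Finally, the numerical constants have not been optimized.

\newpage
\appendix

\section{Technical Results}\label{sec:technical}

Appendix \ref{app:details} fixes notation and Appendix \ref{app:lemmas} states
four lemmas. Theorem \ref{thm:main} is derived from them in Appendix
\ref{app:theorem}, and the lemmas are proved in Appendix \ref{app:proofs}.

\subsection{Additional Details}\label{app:details}

Let $\mc F_t$ be generated by everything before round $t$ together with
$(x_t,\ell_t)$. Write $\E_t$ and $\P_t$ for conditioning on $\mc F_t$. The epoch
containing round $t$, its parameters, and the propensities $p_t(j)$ are
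$\mc F_t$-measurable. Components with $p_t(j)=0$ almost surely do not belong to
$B_t$, and we omit them from sums involving $1/p_t(j)$. Round $t$ is
\emph{regular} if $p_t(j)\ge\theta/2$ for every $j\in B_t$.

The \emph{pattern} of a policy $\pi$ is the binary vector with coordinates
$\I\{j\in\pi(z_i)\}$, for $i\le|S|$ and $j\le K$. Let $\mc V$ be the set of
patterns. It has at most $N$ elements, each with at most $m|S|$ ones. A policy
with pattern $v$ receives the perturbation $\ip\xi v$ in \eqref{eq:leader}. For
a round $t$ of a given epoch, define
\[
C_t(v):=\eta\min\{\hat L_{t-1}(\pi):\pi\text{ has pattern }v\},\qquad
\Phi_t:=\E_\xi\min_{v\in\mc V}\{C_t(v)+\ip\xi v\},
\]
where $\E_\xi$ averages over a fresh noise vector only. Define $C_t^+$ and
$\Phi_t^+$ in the same way after adding the estimate of round $t$, before any
restart. Put
\[
D_t:=(\Phi_t^+-\Phi_t)/\eta .
\]
The pattern minimizing $C_t(v)+\ip\xi v$ is almost surely unique, and it is the
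pattern of $\hat\pi$. It determines whether the draw is ambiguous and which
components the draw contains. Hence the oracle's tie-breaking has no effect on
the analysis.

We use Ville's inequality \citep{ville1939}: a nonnegative supermartingale that
starts at $1$ ever reaches $1/a$ with probability at most $a$.

\subsection{Some Useful Lemmas}\label{app:lemmas}

\begin{lemma}\label{lem:isolation}
\textbf{[Proof in Section \ref{pf:isolation}]} (Multiplicative isolation)
Let $\mc V\subseteq\{0,1\}^n$, let $C:\mc V\to\mathbb R$ be arbitrary, and let
$\xi$ have independent standard logistic coordinates. Fix $v\in\mc V$ and set
\[
\gap_v(\xi):=\min_{u\in\mc V\setminus\{v\}}\{C(u)+\ip\xi u\}-C(v)-\ip\xi v,
\qquad G_v(c):=\P\{\gap_v(\xi)>c\},
\]
with $\min\emptyset=\infty$. Let $P_v:=G_v(0)$, which is positive because $\xi$
has full support. For all $c\ge0$, the following hold.
\begin{enumerate}
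\item[(a)] $G_v(c)\ge P_v^{\exp(c)}\ge P_v\{1-c\,\beta_1(P_v)\}$.
\item[(b)] If $v$ has $d$ ones and $\ip v{v-u}\ge h$ for all
$u\in\mc V\setminus\{v\}$, then $G_v(c)\ge P_v\{1-c\,\beta_2(P_v)\}$.
\end{enumerate}
\end{lemma}

The remaining lemmas concern Algorithm \ref{alg:tpl} in any of the three cases
of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:potential}
\textbf{[Proof in Section \ref{pf:potential}]} (Increments of the potential)
In every round, $D_t\ge0$. In a regular round,
\begin{equation}\label{eq:increment}
D_t\ge\sum_{j\in B_t}p_t(j)\{y_t(j)-\gamma y_t(j)^2\}.
\end{equation}
For every initial segment $I$ of an epoch and every $\pi\in\Pi$,
\begin{equation}\label{eq:telescope}
\sum_{t\in I}D_t\le\sum_{t\in I}\hat\ell_t(\pi(x_t))+W/\eta .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:thinning}
\textbf{[Proof in Section \ref{pf:thinning}]} (Thinning and resampling)
In every round $t$, the following hold.
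\begin{enumerate}
\item[(a)] Given $\mc F_t$ and $B_t$, for $j\in B_t$ the variable $p_t(j)y_t(j)$
has mean $\{1+\theta/p_t(j)\}\ell_t(j)$. If $p_t(j)\ge\theta/2$, its second
moment is at most $26\,\ell_t(j)^2$.
\item[(b)] $\E_t\,y_t(j)\le\ell_t(j)/(1-K\theta)$ for every $j\in[K]$.
\item[(c)] $\P_t(\text{round $t$ is not regular})\le\delta/(8t^2)$.
\item[(d)] Given $\mc F_t$, the expected number of draws is at most
$2+2Kr_t+4K$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:epoch}
\textbf{[Proof in Section \ref{pf:epoch}]} (Time-uniform regret within epochs)
With probability at least $1-\delta$, for every epoch $(g,k)$ that occurs, every
initial segment $I$ of it, and every $\pi\in\Pi$,
\[
\sum_{t\in I}\{\ell_t(A_t)-\ell_t(\pi(x_t))\}\le58\cdot2^kK\Gamma_{g,k}.
\]
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}\label{app:theorem}

Each draw uses at most two oracle calls, so Lemma \ref{lem:thinning}(d) gives
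the claim about the number of calls. For the regret, work on the event of Lemma
\ref{lem:epoch}. Fix $T$ and a policy $\pi^*$ whose loss up to time $T$ is
$L_T^*$.

\paragraph{Part 1: Regret of One Stage}
Consider a stage $g$ that contains a round $t\le T$. Let $(g,k)$ be its last
epoch containing such a round. Let $L^{(g)}$ be the loss of $\pi^*$ in this
stage up to time $T$, and let $R^{(g)}$ be the regret against $\pi^*$ over the
same rounds.

Increasing $k$ by one adds $\log2$ to $\log(2eN/\theta)$ and adds $2\log2$ to
$\log(N/\delta_{g,k}^2)$. Neither quantity more than doubles. Hence
$\Gamma_{g,k'-1}\le\Gamma_{g,k'}\le2\Gamma_{g,k'-1}$ for all $k'\ge1$. Summing
Lemma \ref{lem:epoch} over the epochs $(g,0),\ldots,(g,k)$ gives
\begin{equation}\label{eq:stage-sum}
R^{(g)}\le116\cdot2^kK\Gamma_{g,k}.
\end{equation}

Suppose $k\ge6$. Epoch $(g,k-1)$ ended before time $T$, and the learner's loss
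in it was at least $4^kK\Gamma_{g,k-1}$. Lemma \ref{lem:epoch}, applied to that
epoch, shows that
\[
L^{(g)}\ge(4^k-58\cdot2^{k-1})K\Gamma_{g,k-1}
\ge2\cdot4^{k-1}K\Gamma_{g,k-1}\ge4^{k-1}K\Gamma_{g,k}.
\]
Thus, whether or not $k\ge6$,
\begin{equation}\label{eq:level}
2^k\le32+2\sqrt{L^{(g)}/(K\Gamma_{g,k})}\le32+2\sqrt{L_T^*}.
\end{equation}
Substituting the first inequality of \eqref{eq:level} into \eqref{eq:stage-sum}
yields
\begin{equation}\label{eq:stage}
R^{(g)}\le232\sqrt{K\Gamma_{g,k}L^{(g)}}+3712\,K\Gamma_{g,k}.
\end{equation}
The second inequality of \eqref{eq:level} gives, with universal constants,
\begin{equation}\label{eq:logs}
\log(2eN/\theta)=O(\Lambda_T),\qquad
\log(N/\delta_{g,k}^2)=O\big(\Lambda_T+\log(g+1)+\log(1/\delta)\big).
\end{equation}

\paragraph{Part 2: The Three Cases}
Under Assumption \ref{as:separator}, no draw is ambiguous, so $g=0$ is the only
stage and $|S|=d$. By \eqref{eq:logs}, $\Gamma_{0,k}=O(\Psi_T(d))$, and
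\eqref{eq:stage} proves \eqref{eq:main}.

Under Assumption \ref{as:robust}, there is again one stage. Now
$W\le5\sqrt{d\log N}$ and $b=O(\sqrt{d\Lambda_T}/h)$. Since $d/h\ge1$, we obtain
$\Gamma_{0,k}=O((d/h)\Lambda_T+\log(1/\delta))$, and \eqref{eq:stage} proves
\eqref{eq:main}.

Finally, suppose the initial list is empty. A context is appended only if two
policies differ there while agreeing on the current list. Therefore
$g=|S|\le d_E$, and there are at most $d_E+1$ stages. Since
$\log(g+1)\le\sqrt{d_E}$, \eqref{eq:logs} gives $\Gamma_{g,k}=O(\Psi_T(d_E))$ in
every stage. By the Cauchy--Schwarz inequality,
$\sum_g\sqrt{L^{(g)}}\le\sqrt{(d_E+1)L_T^*}$. Summing \eqref{eq:stage} over the
stages proves \eqref{eq:main}. \hfill$\square$

\subsection{Proof of Technical Lemmas}\label{app:proofs}

\subsubsection{Proof of Lemma \ref{lem:isolation}}\label{pf:isolation}

\paragraph{Part (a)}
Put $\lambda:=e^c\ge1$. For every $a\in\mathbb R\cup\{\infty\}$, Bernoulli's
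inequality gives
\begin{equation}\label{eq:logistic}
F(a-c)=(1+\lambda e^{-a})^{-1}\ge(1+e^{-a})^{-\lambda}=F(a)^\lambda .
\end{equation}
By symmetry, the variables $\zeta_i:=(2v_i-1)\xi_i$ are independent and standard
logistic. For $u\ne v$, let $J_u:=\{i:u_i\ne v_i\}$, which is nonempty, and let
$a_u:=C(u)-C(v)$. Since $\ip\xi{v-u}=\sum_{i\in J_u}\zeta_i$, the probability
$G_v(c)$ equals
\[
Q(c):=\P\Big(\sum_{i\in J_u}\zeta_i<a_u-c\ \text{ for every }u\Big).
\]
We prove $Q(c)\ge Q(0)^\lambda$ for every finite family of nonempty sets
$J_u\subseteq[n]$, with repetitions allowed, and all real thresholds $a_u$. The
proof is by induction on $n$. For $n=0$ the family is empty and $Q\equiv1$.

Let $n\ge1$. Let $a$ be the smallest $a_u$ among the constraints with
$J_u=\{1\}$, with $a=\infty$ if there are none. Given $\zeta_1=z$, the other
constraints involve the nonempty sets $J_u\setminus\{1\}$ and the thresholds
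$a_u-z\I\{1\in J_u\}$. Let $Q_z(c)$ be the probability that they all hold with
margin $c$. The function $f(z):=Q_z(0)$ is nonincreasing, and
$Q_z(c)\ge f(z)^\lambda$ by the induction hypothesis. Hence
\begin{align*}
Q(c)&=F(a-c)\,\E[Q_{\zeta_1}(c)\mid\zeta_1<a-c]\\
&\ge F(a)^\lambda\,\E[f(\zeta_1)^\lambda\mid\zeta_1<a-c]
   &&\text{by \eqref{eq:logistic} and induction}\\
&\ge F(a)^\lambda\,\E[f(\zeta_1)^\lambda\mid\zeta_1<a]
   &&\text{since $f$ is nonincreasing}\\
&\ge\big\{F(a)\,\E[f(\zeta_1)\mid\zeta_1<a]\big\}^\lambda
   &&\text{by Jensen's inequality.}
\end{align*}
The last expression is $Q(0)^\lambda$, which proves the first inequality.

For the second inequality, write $\kappa:=\log(1/P_v)$. It is trivial if
$c(1+\kappa)\ge1$. Otherwise $c<1$, so $e^c-1\le c/(1-c)$, and
\[
P_v^{\lambda-1}\ge1-\kappa(e^c-1)\ge\frac{1-c(1+\kappa)}{1-c}
\ge1-c(1+\kappa)=1-c\,\beta_1(P_v).
\]

\paragraph{Part (b)}
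For $s\ge0$, let $\mc E_s:=\{\gap_v(\xi+sv)>0\}$ and $H(s):=\P(\mc E_s)>0$. The
hypothesis gives $\gap_v(\xi+sv)\le\gap_v(\xi)-sh$. Therefore
\[
G_v(c)\ge H(c/h),\qquad H(s)\le H(0)=P_v .
\]
The logarithmic derivative of the logistic density is $-\tanh(z/2)$, which is
bounded. We may thus differentiate the shifted density under the integral to get
\[
H'(s)=\E[Y\,\I\{\mc E_s\}],\qquad Y:=\sum_{i:v_i=1}\tanh(\xi_i/2).
\]
The $d$ summands of $Y$ are independent, centered and bounded by $1$ in absolute
value. By Jensen's inequality and Hoeffding's lemma, for every $a>0$,
\[
\exp\{a\,\E[-Y\mid\mc E_s]\}\le\E e^{-aY}/H(s)\le e^{a^2d/2}/H(s).
\]
Optimizing over $a$ gives $\E[-Y\mid\mc E_s]\le\sqrt{2d\log(1/H(s))}$.

The function $p\mapsto p\sqrt{\log(e/p)}$ has derivative
$\sqrt{\log(e/p)}-1/\{2\sqrt{\log(e/p)}\}$, which is positive and decreasing on
$(0,1]$. So this function is increasing and concave. Using $H(s)\le P_v$, we
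obtain $H'(s)\ge-P_v\sqrt{2d\log(e/P_v)}$. Integration over $[0,c/h]$ completes
the proof. \hfill$\square$

\subsubsection{Proof of Lemma \ref{lem:potential}}\label{pf:potential}

The estimates are nonnegative, so $C_t^+\ge C_t$ and $D_t\ge0$.

\paragraph{Proof of \eqref{eq:increment}}
Apply Lemma \ref{lem:isolation} with $C=C_t$. Under Assumption \ref{as:robust},
each pattern has $d$ ones, and $\ip v{v-u}$ counts the indices at which the two
policies differ, so part (b) applies. In all three cases, therefore,
$G_v(c)\ge P_v\{1-c\beta(P_v)\}$.

Let $\mc U$ be the set of patterns whose policies all take the same action at
$x_t$, and denote that action by $A(v)$. Then
$p_t(j)=\sum_{v\in\mc U:\,j\in A(v)}P_v$. For $v\in\mc U$, the cost of $v$
increases by exactly $c_v:=\eta\hat\ell_t(A(v))$, and no other cost decreases.
If $v$ is the minimizer for the noise $\xi$, the minimum thus increases by at
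least $\min\{c_v,\gap_v(\xi)\}$. The events $\{\gap_v(\xi)>0\}$ are disjoint, so
\begin{equation}\label{eq:cells}
\eta D_t\ge\sum_{v\in\mc U}\int_0^{c_v}G_v(c)\,dc
\ge\sum_{v\in\mc U}\Big\{P_vc_v-\tfrac12P_v\beta(P_v)c_v^2\Big\}.
\end{equation}
By the Cauchy--Schwarz inequality,
$c_v^2\le\eta^2m\sum_{j\in A(v)}\hat\ell_t(j)^2$. For both choices of $\beta$,
the function $\beta$ is decreasing and $p\beta(p)$ is concave. There are at most
$N$ patterns, so for $j\in B_t$ in a regular round, Jensen's inequality gives
\[
\sum_{v\in\mc U:\,j\in A(v)}P_v\beta(P_v)
\le p_t(j)\,\beta\big(p_t(j)/N\big)\le p_t(j)\,b .
\]
The estimates vanish outside $B_t$, and $\eta mb=\gamma$. Hence \eqref{eq:cells}
yields
\[
D_t\ge\sum_{j\in B_t}p_t(j)\big\{\hat\ell_t(j)-\tfrac\gamma2\hat\ell_t(j)^2\big\}.
\]
Finally, $y-\gamma y^2/2\le\gamma^{-1}\log(1+\gamma y)\le y$ for $y\ge0$, which
gives \eqref{eq:increment}.

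\paragraph{Proof of \eqref{eq:telescope}}
The increments $\eta D_t$ telescope within an epoch. Since the noise is
centered, the potential after the last round of $I$ is at most
$\eta\sum_{t\in I}\hat\ell_t(\pi(x_t))$. By symmetry of the noise, the potential
at the start of the epoch is $-\E\max_v\ip\xi v$. It remains to show
$\E\max_v\ip\xi v\le W$.

This is trivial if $S$ is empty. Otherwise put $n:=m|S|$. For $0<s\le1/2$, the
moment generating function of a standard logistic variable $\zeta$ satisfies
\[
\E e^{s\zeta}=\prod_{l\ge1}(1-s^2/l^2)^{-1}
\le\exp\Big(\tfrac43s^2\sum_{l\ge1}l^{-2}\Big)\le e^{9s^2/4}.
\]
Bounding the maximum of the exponentials by their sum gives
$\E\max_v\ip\xi v\le s^{-1}\log N+9sn/4$. With
$s=\min\{\frac12,\frac23\sqrt{(\log N)/n}\}$, the right side is at most
$2\log N+3\sqrt{n\log N}=W$. \hfill$\square$

\subsubsection{Proof of Lemma \ref{lem:thinning}}\label{pf:thinning}

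Condition on $\mc F_t$, and write $p_j:=p_t(j)$ and $r:=r_t$.

\paragraph{Part (a)}
The counts $\tau,\tau'$ are independent geometric variables with mean $1/p_j$
and second moment at most $2/p_j^2$. Thus $w:=\tau(1+\theta\tau')$ satisfies
\[
p_j\E w=1+\theta/p_j,\qquad
p_j^2\,\E w^2\le2\big(1+2\theta/p_j+2\theta^2/p_j^2\big).
\]
The second expression is at most $26$ when $p_j\ge\theta/2$.

\paragraph{Part (b)}
Let $\alpha_j$ be the probability that a test of $j$ passes. The test passes
exactly when $\tau_1+\cdots+\tau_r\le U$, where the $\tau_i$ are independent
geometric waiting times. With $\bar\tau$ denoting their average,
$\alpha_j=\E(1-\theta\bar\tau)_+$. Dropping the positive part gives a lower
bound. Convexity and $(1-\theta\tau_1)_+\le(1+\theta)^{-\tau_1}$ give an upper
bound:
\begin{equation}\label{eq:alpha}
1-\frac\theta{p_j}\le\alpha_j\le\E(1+\theta)^{-\tau_1}=\frac{p_j}{p_j+\theta}.
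\end{equation}
Let $Z$ be the probability that a candidate is accepted. By a union bound and
\eqref{eq:alpha},
\[
Z\ge1-\sum_jp_j(1-\alpha_j)\ge1-K\theta\ge\tfrac12 .
\]
The attempts are independent and identically distributed, and an accepted
candidate containing $j$ must pass the test of $j$. Hence
\begin{equation}\label{eq:q}
\P_t(j\in B_t)\le\frac{p_j\alpha_j}{Z}
\le\frac{p_j^2}{(p_j+\theta)(1-K\theta)} .
\end{equation}
Multiplying by $\ell_t(j)\,\E w=\ell_t(j)(p_j+\theta)/p_j^2$ proves (b).

\paragraph{Part (c)}
Suppose $p_j<\theta/2$. A test passes only if $r$ of the first
$\lfloor r/\theta\rfloor$ draws contain $j$. Markov's inequality, applied to $2$
raised to the number of such draws, gives
\[
\alpha_j\le2^{-r}(1+p_j)^{r/\theta}\le(\sqrt e/2)^r\le e^{-r/6}
\le\delta/(4t^2).
\]
By the first inequality in \eqref{eq:q}, the probability that $B_t$ includes
such a component is at most
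$2K(\theta/2)\,\delta/(4t^2)\le\delta/(8t^2)$.

\paragraph{Part (d)}
A test of $j$ uses at most $r/p_j$ draws in expectation. One attempt therefore
uses at most $1+\sum_jp_j(r/p_j)\le1+Kr$ draws in expectation. The number of
attempts is a stopping time with mean $1/Z\le2$, so Wald's identity bounds the
draws for action selection by $2+2Kr$. By \eqref{eq:q}, estimation uses
$\sum_j\P_t(j\in B_t)(2/p_j)\le4K$ further draws in expectation.
\hfill$\square$

\subsubsection{Proof of Lemma \ref{lem:epoch}}\label{pf:epoch}

Let $\sigma:=\gamma/m$ and
$X_t:=\ell_t(B_t)\,\I\{\text{round $t$ is regular}\}$. We first show that, for
every round and every fixed $\pi\in\Pi$,
\begin{align}
\E_t\exp\Big[\sigma\Big\{\hat\ell_t(\pi(x_t))
     -\frac{\ell_t(\pi(x_t))}{1-K\theta}\Big\}\Big]&\le1,\label{eq:mg1}\\
\E_t\exp\big[\sigma\{(1-\theta/2)X_t-D_t\}\big]&\le1.\label{eq:mg2}
\end{align}

\paragraph{Proof of \eqref{eq:mg1}}
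Let $A:=\pi(x_t)$. The arithmetic--geometric mean inequality, with $m-|A|$
additional factors equal to $1$, gives
\[
e^{\sigma\hat\ell_t(A)}=\prod_{j\in A}\{1+\gamma y_t(j)\}^{1/m}
\le1+\sigma\sum_{j\in A}y_t(j).
\]
Take expectations, and use Lemma \ref{lem:thinning}(b) and $1+x\le e^x$.

\paragraph{Proof of \eqref{eq:mg2}}
Condition on $B_t$ as well as $\mc F_t$, and write $\E'$ for this expectation.
The value of $X_t$ is now fixed. If the round is not regular, then $X_t=0$ and
$D_t\ge0$, so the exponential is at most $1$. Otherwise define
\[
D':=\min\Big\{D_t,\ \sum_{j\in B_t}p_t(j)y_t(j)\Big\}.
\]
Then $0\le D'\le D_t$, and $D'$ is at least the right side of
\eqref{eq:increment}. Lemma \ref{lem:thinning}(a), together with
$26\gamma=\theta$ and $\ell_t(j)\le1$, gives
\[
\E'D'\ge\sum_{j\in B_t}\Big\{\ell_t(j)+\frac{\theta\ell_t(j)}{p_t(j)}
     -\frac{26\gamma\ell_t(j)^2}{p_t(j)}\Big\}\ge X_t .
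\]
By the same lemma and Minkowski's inequality,
$\E'[(D')^2]\le26X_t^2\le26mX_t$. Since $e^{-x}\le1-x+x^2/2$ for $x\ge0$,
\[
\E'e^{-\sigma D_t}\le\E'e^{-\sigma D'}\le1-\sigma X_t+13\sigma^2mX_t
=1-\sigma(1-\theta/2)X_t\le e^{-\sigma(1-\theta/2)X_t}.
\]
This proves \eqref{eq:mg2}.

\paragraph{Uniformity over Time}
Fix $(g,k)$. This epoch occurs at most once, and whether it contains round $t$
is $\mc F_t$-measurable. For either \eqref{eq:mg1} or \eqref{eq:mg2}, the
running product of the exponentials over the rounds of this epoch is therefore a
nonnegative supermartingale starting at $1$. Apply Ville's inequality at level
$\delta_{g,k}/N$ for each policy in \eqref{eq:mg1}, and at level $\delta_{g,k}$
in \eqref{eq:mg2}. By Lemma \ref{lem:thinning}(c), the probability that one of
these bounds fails in some epoch, or that some round is not regular, is at most
\[
\sum_{g,k\ge0}2\delta_{g,k}+\sum_{t\ge1}\frac{\delta}{8t^2}
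=\frac{3\delta}{8}\sum_{l\ge1}l^{-2}<\delta .
\]

Work on the complementary event. Let $I$ be an initial segment of epoch $(g,k)$,
and write $\Gamma:=\Gamma_{g,k}$, $X:=\sum_{t\in I}X_t$ and
$L(\pi):=\sum_{t\in I}\ell_t(\pi(x_t))$. Using in turn the bound from
\eqref{eq:mg2}, inequality \eqref{eq:telescope}, and the bound from
\eqref{eq:mg1}, we get
\[
(1-\theta/2)X\le\frac{L(\pi)}{1-K\theta}+\frac W\eta
   +\frac1\sigma\log\frac{N}{\delta_{g,k}^2}
=\frac{L(\pi)}{1-K\theta}+\frac{26\Gamma}\theta .
\]
Multiply by $1-K\theta$ and use
$(1-\theta/2)(1-K\theta)\ge1-\frac32K\theta$. This gives
\[
X-L(\pi)\le\tfrac32K\theta X+26\Gamma/\theta .
\]
The epoch ends once the learner's loss reaches
$4^{k+1}K\Gamma=\Gamma/(K\theta^2)$, so $X\le\Gamma/(K\theta^2)+m$. Every round
is regular, and only the last round of an epoch can have an ambiguous accepted
draw. Hence $\sum_{t\in I}\ell_t(A_t)\le X+m$. Since $K\theta\le1/2$ and
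$\Gamma/\theta\ge4m$, we conclude that
\[
\sum_{t\in I}\ell_t(A_t)-L(\pi)\le\frac{55\,\Gamma}{2\theta}+\frac{7m}4
\le\frac{29\,\Gamma}\theta=58\cdot2^kK\Gamma .
\]
\hfill$\square$

\end{document}
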